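\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\C}{{\mathbb{C}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\Q}{{\mathbb{Q}}}
\newcommand{\HH}{{\mathbb{H}}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bx}{\mathbf{x}}
\renewcommand{\O}{{\mathcal{O}}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Nm}{\operatorname{N}}

\begin{document}
\title[Bounded Cartan orbits and real quadratic fields]{Bounded Cartan orbits, badly approximable vectors and real quadratic fields}
\author{Claude}
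\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Margulis's conjecture on bounded orbits of the diagonal group fails on the Hilbert modular quotients of infinitely many real quadratic fields, among them $\Q(\sqrt2)$, $\Q(\sqrt3)$ and $\Q(\sqrt5)$. Measure rigidity fails on these quotients as well. It follows that, over each of these fields, uncountably many vectors are badly approximable for all weights at once.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A real number $x$ is called \emph{badly approximable} when
\[
\inf\{q|qx-p| : p,q\in\Z,\ q\geq1\}>0 .
\]
Such numbers are the endpoints of bounded geodesic rays on the modular surface. Closed geodesics account for countably many of them, the quadratic irrationals, and there are uncountably many others. In higher rank, closed orbits have been expected to be the only source of bounded orbits.

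\subsection{Margulis's conjecture}

Let $K$ be a real quadratic field with ring of integers $\O_K$ and embeddings $\sigma_1,\sigma_2$. These embeddings make $\Gamma=\SL_2(\O_K)$ an irreducible lattice in $G=\SL_2(\R)\times\SL_2(\R)$. The group $A\cong\R^2$ of pairs of positive diagonal matrices acts on the right on the Hilbert modular quotient
\[
X_K=\Gamma\backslash G .
\]
The conjectures of Margulis \cite{M}, which go back to Cassels and Swinnerton-Dyer \cite{CSD}, make two predictions about this action. The second was also put forward by Katok and Spatzier \cite{KS}.
\begin{enumerate}
\item Every bounded $A$-orbit is compact.
\item Every $A$-invariant ergodic probability measure is \emph{homogeneous}, that is, it is the $H$-invariant measure on a closed orbit of a closed subgroup $H\supseteq A$.
\end{enumerate}
Lindenstrauss \cite{L} proved the second statement for measures of positive entropy; see \cite{EKL} for the space of lattices. Without an entropy assumption, both statements have remained open for every $K$.

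\subsection{Weighted approximation in real quadratic fields}

A \emph{weight} is a pair $\br=(r_1,r_2)$ of nonnegative numbers with sum one. For $\bx=(x_1,x_2)\in\R^2$ and $s\geq0$ put
\[
u(\bx)=\left(\begin{pmatrix}1&x_j\\0&1\end{pmatrix}\right)_{j=1,2},\qquad
g(\br)_s=\left(\begin{pmatrix}e^{-r_js}&0\\0&e^{r_js}\end{pmatrix}\right)_{j=1,2}.
\]
We say that $\bx$ is \emph{badly approximable for $\br$} if $\{\Gamma u(\bx)g(\br)_s:s\geq0\}$ is bounded in $X_K$.

Einsiedler, Ghosh and Lytle \cite{EGL} showed that these vectors are winning for Schmidt's game, even on $C^1$ curves. They deduced a version of Schmidt's conjecture over $K$: many vectors are badly approximable for all \emph{rational} weights. They also contrasted this with the scarcity of bounded orbits of the whole group $A$. Schmidt's game handles only countably many weights at a time, and the known vectors that are badly approximable for \emph{all} weights come from compact $A$-orbits. Their coordinates are quadratic over $K$.

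\subsection{Main Results}

Consider the following condition on $K$:
\begin{equation}\label{eq:cond}
1+\eta^2=a^2+3b^2\quad\text{for some unit $\eta\in\O_K^\times\setminus\{\pm1\}$ and some $a,b\in K$.}
\end{equation}

\begin{theorem}\label{thm:main}
Let $K$ be a real quadratic field satisfying \eqref{eq:cond}. Then there is a compact $A$-invariant set $\Omega\subset X_K$ which contains
\begin{enumerate}
\item infinitely many compact $A$-orbits,
\item continuum many $A$-orbits that are not compact, and
\item an $A$-minimal set which contains no compact orbit and supports an $A$-invariant ergodic probability measure that is not homogeneous.
\end{enumerate}
\end{theorem}

In Diophantine terms this gives:

\begin{corollary}\label{cor:main}
If $K$ satisfies \eqref{eq:cond}, there are continuum many $\bx\in\R^2$ for which
\[
\{\Gamma u(\bx)g(\br)_s : s\geq0,\ \br\text{ a weight}\}
\]
is bounded in $X_K$. In particular, there are non-algebraic vectors that are badly approximable for all weights.
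\end{corollary}

The next theorem shows that many fields satisfy the condition.

\begin{theorem}\label{thm:fields}
Condition \eqref{eq:cond} holds for $\Q(\sqrt2)$, $\Q(\sqrt3)$ and $\Q(\sqrt5)$. It also holds for $\Q(\sqrt{36m^2-1})$ whenever $m\geq1$ has no prime factor congruent to $5$ modulo $12$. Among the real quadratic fields having a totally positive unit $\eta\neq1$ of trace at most $Y$, of which there are fewer than $Y$, the number satisfying \eqref{eq:cond} is $\gg Y(\log Y)^{-1/4}$ as $Y\to\infty$.
\end{theorem}

\noindent Remarks:
\begin{enumerate}
\item Our method does not reach every real quadratic field. In particular, \eqref{eq:cond} fails if $2$ or $3$ splits in $K$; see \S\ref{sec:obstruction}. We obtain nothing about $\SL_3(\Z)\backslash\SL_3(\R)$ or about Littlewood's conjecture.

\item If $\Gamma gA$ is bounded, the product of the four coordinates is bounded away from zero on the nonzero vectors of the lattice $\O_K^2g\subset\R^4$; see \eqref{eq:product}. Theorem~\ref{thm:main} therefore gives uncountably many non-proportional products of four linear forms with positive minimum. Only countably many of them are multiples of rational forms.

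\item The closest earlier result is that of Wang and Wei \cite{WW}. They construct bounded orbits with non-homogeneous closure for the Cartan subgroup on quotients of symplectic groups, and for non-maximal diagonal groups on the space of lattices. Their symplectic examples are built from bounded geodesics on the modular surface. Unbounded orbits with non-homogeneous closure on Hilbert modular quotients were found by Tomanov \cite{T}, and a bounded non-closed orbit in positive characteristic by Huang and Shi \cite{HS}.

\item We first treat the unit $\eta$ as a variable $t$. The substitution $t\mapsto t^3$ extends to an endomorphism of a quaternion algebra over $\Q(t)$, and this endomorphism acts as a $3\times3$ substitution on finitely many types of squares in a product of two trees. We then put $t=\eta$.

\item Several ideas are borrowed. Describing flats by tilings with quaternions is due to Mozes \cite{Mo}. Self-similarity under $t\mapsto t^2$ underlies the counterexamples to the $t$-adic Littlewood conjecture of Adiceam, Nesharim and Lunnon \cite{ANL} and of Lai and Sprang \cite{LS}. Along a single row, our substitution is a non-compact form of Grover's recursion with phase $\pi/3$ \cite{Gr}. Section~\ref{sec:isolation} follows the isolation argument of \cite{CSD,LW}; see also \cite{AW}.
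\end{enumerate}

\section{Isolation of compact orbits}\label{sec:isolation}

In this section we deduce Theorem~\ref{thm:main}(3) from Theorem~\ref{thm:main}(2). The argument is standard, and we include it because it is short.

To $\Gamma g\in X_K$ we attach the module $\O_K^2g$, whose elements are pairs $v=(v^{(1)},v^{(2)})$ of row vectors. Mahler's criterion, in the form of \cite[\S2]{EGL}, says that a subset of $X_K$ is bounded if and only if $\|v^{(1)}\|\,\|v^{(2)}\|$ has a positive lower bound on the nonzero vectors of the attached modules. Minimizing over $A$, we find that $\Gamma gA$ is bounded if and only if
\begin{equation}\label{eq:product}
\inf_{0\neq v\in\O_K^2g}\bigl|v^{(1)}_1v^{(1)}_2v^{(2)}_1v^{(2)}_2\bigr|>0 .
\end{equation}

By a \emph{root subgroup} we mean the upper or lower unipotent subgroup of one of the two factors of $G$.

\begin{lemma}\label{lem:ray}
Let $\{n(s):s\in\R\}$ be a root subgroup. A compact $A$-invariant subset of $X_K$ contains no set of the form $\{\Gamma g\,n(s):s>0\}$ or $\{\Gamma g\,n(s):s<0\}$.
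\end{lemma}

\begin{proof}
By symmetry, let $n(s)$ be upper triangular in the first factor. The vectors $v^{(1)}$ with $v\in\O_K^2g$ are dense in $\R^2$. So we can choose $v$ such that $s=-v^{(1)}_2/v^{(1)}_1$ has the required sign. Then $v\,n(s)$ has a zero coordinate, and $\Gamma g\,n(s)A$ is unbounded by \eqref{eq:product}.
\end{proof}

\begin{lemma}\label{lem:isolation}
Let $M\subset X_K$ be compact and $A$-invariant. Every compact orbit $zA\subseteq M$ is open in $M$.
\end{lemma}

\begin{proof}
Suppose not. Then $M$ contains points $z\exp(w_k)$, where the $w_k$ are nonzero, lie in the sum of the four root spaces, and tend to $0$. Passing to a subsequence, we may assume that one fixed root coordinate of $w_k$ is never zero. Let $n(\cdot)$ be the corresponding root subgroup, say in the first factor.

Some element of $A$ in the first factor rescales this coordinate to absolute value one. The stabilizer $A_z$ is a lattice in $A$, so there is $a_k\in A_z$ at bounded distance from that element. The other three coordinates of $\operatorname{Ad}(a_k^{-1})w_k$ tend to zero. Hence a subsequence of $z\exp(w_k)a_k$ converges to a point $z\,n(s)\in M$ with $s\neq0$.

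It follows that $z\,n(\lambda s)\in M$ for every value $\lambda$ of the root on $A_z$. The root is injective on $A_z$, because an element of $\Gamma$ with trivial first component is trivial. Its values therefore form a dense subgroup of $\R_{>0}$. This contradicts Lemma~\ref{lem:ray}.
\end{proof}

\begin{proposition}\label{prop:minimal}
The closure of a bounded non-compact $A$-orbit contains no compact orbit and supports no homogeneous $A$-invariant probability measure.
\end{proposition}

\begin{proof}
Call the closure $M$. A compact orbit in $M$ would be open by Lemma~\ref{lem:isolation}, so it would meet, and hence equal, the given orbit.

Suppose that $M$ contains a closed orbit $yH$ with $H\supseteq A$. If $\dim H>2$, the Lie algebra of $H$ contains a root space, contrary to Lemma~\ref{lem:ray}. If $\dim H=2$, the $A$-orbits in $yH$ are open in $yH$. They are then also closed, hence compact, which we have excluded.
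\end{proof}

Such a closure contains a minimal set. Since $A$ is abelian, this minimal set carries an ergodic invariant probability measure. Thus (2) implies (3) in Theorem~\ref{thm:main}.

\section{A quaternion algebra over $\Q(t)$}

Let $E=\Q(\sqrt{-3})$, and let $\mu$ be the group of sixth roots of unity in $E$. A bar denotes complex conjugation of coefficients. Consider the quaternion algebra
\[
B=E(t)\oplus E(t)J,\qquad J^2=1+t^2,\qquad J\alpha=\bar\alpha J ,
\]
over $\Q(t)$. Its multiplication is
\begin{equation}\label{eq:mult}
(\alpha+\beta J)(\alpha'+\beta'J)=\alpha\alpha'+(1+t^2)\beta\bar\beta'+(\alpha\beta'+\beta\bar\alpha')J .
\end{equation}
The conjugate and the reduced norm of $g=\alpha+\beta J$ are
\[
g^*=\bar\alpha-\beta J,\qquad \Nm(g)=gg^*=\alpha\bar\alpha-(1+t^2)\beta\bar\beta .
\]

Let $\Sigma$ be the finite set of elements
\[
[x,y,z]=x+yt+zJ,\qquad x,y,z\in\mu .
\]
It is stable under $*$ and under multiplication by $\mu$ on either side. Moreover
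\begin{equation}\label{eq:norm}
\Nm[x,y,z]=(x\bar y+\bar xy)t=\begin{cases}\pm2t&\text{if }y=\pm x,\\ \pm t&\text{otherwise.}\end{cases}
\end{equation}

Let $Z=\{\pm2^at^b:a,b\in\Z\}$, and let $\Delta\subset B^\times$ be the group generated by $\Sigma$, $\mu$ and $Z$. Every $g\in\Delta$ has $\Nm(g)\in Z$, so $g^{-1}\in Zg^*$. The coefficients $\alpha,\beta$ of an element of $\Delta$ lie in $\O_E[\frac12][t,t^{-1}]$.

Let $\omega$ be either primitive cube root of unity. Since
\begin{equation}\label{eq:cube}
1+t^6=(1+t^2)(1+\omega t^2)(1+\bar\omega t^2),
\end{equation}
there is a ring endomorphism $\phi=\phi_\omega$ of $B$ which fixes $E$ pointwise and satisfies
\[
\phi(t)=t^3,\qquad \phi(J)=(1+\omega t^2)J .
\]
The whole construction rests on the following identities.

\begin{lemma}\label{lem:identities}
Let $[x,y,z]\in\Sigma$ and put $W=\phi([x,y,z])$,
\[
V=x+zJ,\qquad H=yt+\omega zJ,\qquad P=[x,\omega y,z],\qquad Q=[x,\bar\omega y,z].
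\]
Then the seven elements
\[
V^*P,\quad H^*P,\quad QV^*,\quad QH^*,\quad H^*WV^*,\quad V^*WH^*,\quad P^*WQ^*
\]
belong to $Z\Sigma$. In particular $V,H,W\in\Delta$, and $\phi(\Delta)\subseteq\Delta$.
\end{lemma}

\begin{proof}
We have $\Nm(V)=-t^2$ and $\Nm(H)=-1$. Also
\[
P=V+\omega yt=x+H\omega,\qquad Q=V+\bar\omega yt=x+\bar\omega H,\qquad W=V+t^2H .
\]
Write $u=\bar xy$. The expressions for $P$ and $Q$ give
\begin{align*}
V^*P&=t\,[\omega u,-1,-\bar\omega\bar yz], & H^*P&=[-\omega,\bar u,-\omega\bar xz],\\
QV^*&=t\,[\bar\omega u,-1,-\bar\omega yz], & QH^*&=[-\bar\omega,\bar u,-\omega xz].
\end{align*}
The expression for $W$, together with $1+\omega=-\bar\omega$, gives
\[
H^*WV^*=V^*WH^*=-t^2(V+H)^*=-t^2\,[x,y,-\bar\omega z]^* .
\]

For the last element put $m=\bar\omega\bar u+\omega t$. By \eqref{eq:mult},
\begin{align*}
P^*W&=(1+\bar\omega\bar ut)(1+ut^3)-(1+t^2)(1+\bar\omega t^2)\\
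&\qquad+\bar xz\bigl((1+\bar\omega\bar ut)(1+\omega t^2)-(1+\bar ut^3)\bigr)J\\
&=t\,\bigl(m+ut^2+\bar xz\,mJ\bigr).
\end{align*}
Multiply on the right by $Q^*=\bar x(1+\omega\bar ut)-zJ$ and use
\[
(m+ut^2)(1+\omega\bar ut)-(1+t^2)m=\bar u^2t+ut^2,\qquad m(1+\bar\omega ut)-(m+ut^2)=\omega t .
\]
The result is $P^*WQ^*=t^2\,[\bar x\bar u^2,\bar xu,\omega z]$.
\end{proof}

\section{A model case}

In this section the two hyperbolic planes are replaced by the trees attached to the places $t=\infty$ and $t=0$ of $\Q(t)$. We construct flats that are made of finitely many types of squares. The next section transfers them to $X_K$.

\subsection{The two trees}

For $v=\infty$ put $s=1/t$, and for $v=0$ put $s=t$. In both cases $1+t^2$ has a square root $r$ in $\Q((s))$, namely $t(1+s^2)^{1/2}$ and $(1+s^2)^{1/2}$ respectively. Let $E(t)$ act on $E((s))$ by multiplication, and let $J$ act by $\xi\mapsto r\bar\xi$. This identifies $B\otimes\Q((s))$ with $\End_{\Q((s))}E((s))$, and $\Nm$ with the determinant.

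Hence $B^\times$ acts on the tree $T_v$ of homothety classes of $\Q[[s]]$-lattices in $E((s))$. Let $o_v$ be the class of $E[[s]]$, and write $d_v(g)$ for the distance from $o_v$ to $go_v$. The endomorphism ring of $E[[s]]$ is $E[[s]]+E[[s]]r^{-1}J$. So for $g=\alpha+\beta J$ the elementary divisor theorem gives
\begin{equation}\label{eq:dist}
\begin{aligned}
d_\infty(g)&=2\max(\deg\alpha,\,1+\deg\beta)-\deg\Nm(g),\\
d_0(g)&=\ord\Nm(g)-2\min(\ord\alpha,\,\ord\beta),
\end{aligned}
\end{equation}
where $\ord$ is the order of vanishing at $t=0$. Thus $(d_\infty,d_0)=(1,1)$ on $\Sigma$. For the elements $H$ and $V$ of Lemma~\ref{lem:identities}, this pair equals $(2,0)$ and $(0,2)$ respectively.

Put $\mathcal T=T_\infty\times T_0$ and $o=(o_\infty,o_0)$.

\begin{lemma}\label{lem:stab}
The stabilizer of $o$ in $\Delta$ is $Z\mu$.
\end{lemma}

\begin{proof}
Clearly $Z\mu$ fixes $o$. Suppose that $g=\alpha+\beta J\in\Delta$ fixes $o$ and has norm $\pm2^at^b$. By \eqref{eq:dist},
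\[
\min(\ord\alpha,\ord\beta)=b/2=\max(\deg\alpha,1+\deg\beta).
\]
As $\alpha,\beta$ are Laurent polynomials, this forces $\beta=0$ and $\alpha=ct^{b/2}$. Here $c\in\O_E[\frac12]$ and $c\bar c=2^a$. Since $2$ is prime in $\O_E$, we get $c\in2^{\Z}\mu$.
\end{proof}

\begin{lemma}\label{lem:embed}
There is a map $\phi:\mathcal T\to\mathcal T$ with $\phi(o)=o$ and $\phi(gq)=\phi(g)\phi(q)$ for all $g\in B^\times$ and $q\in\mathcal T$. It is a product of two maps $T_v\to T_v$, each of which multiplies distances by $3$.
\end{lemma}

\begin{proof}
Put $c_0=(1+\omega s^2)^{1/2}$ and $c_\infty=\bar\omega(1+\bar\omega s^2)^{1/2}$. These are units of $E[[s]]$. By \eqref{eq:cube},
\[
(1+\omega t^2)\,r(s)\,\bar c_v=c_v\,r(s^3).
\]
So the map $\psi(\xi)(s)=c_v\,\xi(s^3)$ satisfies $\psi(g\xi)=\phi(g)\psi(\xi)$ for $g=J$, and hence for all $g\in B$.

Send each lattice to the $\Q[[s]]$-span of its image under $\psi$. This is equivariant and fixes $o_v$. It cubes elementary divisors, so it triples distances between vertices. We extend it linearly along edges.
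\end{proof}

\subsection{Tiles}

For $g\in\Sigma$, the vertices $o$ and $go$ are opposite corners of a unique unit square of $\mathcal T$. A \emph{tile} is a $\Delta$-translate of such a square.

Call a vertex of $\mathcal T$ \emph{even} if it is joined to $o$ by an edge path of even length. Each generator of $\Delta$ sends $o$ to an even vertex, so $\Delta$ preserves the even vertices. Thus the two even corners of a tile lie in $\Delta o$. Lemma~\ref{lem:stab} shows that, for $\delta,\delta'\in\Delta$,
\begin{equation}\label{eq:tile}
\delta o\text{ and }\delta'o\text{ are opposite corners of a tile}\iff\delta^{-1}\delta'\in Z\Sigma .
\end{equation}

\begin{proposition}\label{prop:subst}
The image of a tile under $\phi$ is a union of nine tiles.
\end{proposition}

\begin{proof}
Since $\phi(\Delta)\subseteq\Delta$, we may assume that the tile has corners $o$ and $[x,y,z]o$. We use the notation of Lemma~\ref{lem:identities}. The image is the product of the segments $[o_\infty,Wo_\infty]$ and $[o_0,Wo_0]$. We identify it with $[0,3]^2$, so that $o=(0,0)$ and $Wo=(3,3)$. We claim that its other even vertices are
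\begin{align*}
Po&=(1,1), & Ho&=(2,0), & Vo&=(0,2),\\
WQ^*o&=(2,2), & WV^*o&=(3,1), & WH^*o&=(1,3).
\end{align*}

To see this, consider the three chains
\[
o,\ Po,\ WQ^*o,\ Wo;\qquad o,\ Ho,\ WV^*o,\ Wo;\qquad o,\ Vo,\ WH^*o,\ Wo .
\]
By Lemma~\ref{lem:identities}, the lengths of their successive steps in the two trees are
\[
(1,1),(1,1),(1,1);\qquad (2,0),(1,1),(0,2);\qquad (0,2),(1,1),(2,0).
\]
In each tree the lengths add up to $3$. So each chain runs along the segment $[o_v,Wo_v]$, which proves the claim.

Each of the nine unit squares has one diagonal with even endpoints $\delta o,\delta'o$. Up to a factor in $Z$, the elements $\delta^{-1}\delta'$ are as follows, with the squares drawn in their natural positions:
\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{|c|c|c|}\hline
V^*WH^*&QH^*&Q\\ \hline
V^*P&P^*WQ^*&QV^*\\ \hline
P&H^*P&H^*WV^*\\ \hline
\end{array}
\]
All of them lie in $Z\Sigma$ by Lemma~\ref{lem:identities}. By \eqref{eq:tile}, all nine squares are tiles.
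\end{proof}

\subsection{Tiled flats}\label{sec:flats}

A \emph{tiled flat} is a product of a line in $T_\infty$ and a line in $T_0$, all of whose unit squares are tiles.

To obtain a first example, take the commuting elements $g_\pm=1\pm t+J\in\Sigma$. In the basis $1,\sqrt{-3}$ of $E((s))$ they are diagonal, with entries $1\pm t+r$ and $1\pm t-r$. Let $F_\varnothing$ be the product of the two lines determined by this basis. Comparing the valuations of the entries shows that, with suitable orientations, $g_\pm$ translates $F_\varnothing$ by $(\pm1,1)$. These two translations generate a group acting transitively on the even vertices of $F_\varnothing$. Hence $F_\varnothing$ is tiled.

Now let $w=(\omega_0,\dots,\omega_{n-1})$ be a word in the two primitive cube roots of unity. Put
\[
\phi_w=\phi_{\omega_0}\circ\dots\circ\phi_{\omega_{n-1}},\qquad F_w=\phi_w(F_\varnothing).
\]
By Lemma~\ref{lem:embed} and Proposition~\ref{prop:subst}, $F_w$ is a tiled flat. The elements
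\begin{equation}\label{eq:periods}
\phi_w(g_\pm)=1\pm t^{3^n}+\Pi_w(t)J,\qquad\text{where}\quad \Pi_w(t)=\prod_{k<n}\bigl(1+\omega_kt^{2\cdot3^k}\bigr),
\end{equation}
lie in $\Delta$ and translate $F_w$ by $3^n(\pm1,1)$.

\section{Proof in the arithmetic case}

We now prove Theorem~\ref{thm:main} and Corollary~\ref{cor:main}. Let $\HH$ be the hyperbolic plane, on which $\operatorname{PGL}_2(\R)$ acts as the full isometry group. A \emph{flat} of $\HH\times\HH$ is a product of two geodesics.

Every flat has the form $gA\cdot(i,i)$ with $g\in G$, and it determines the coset $gA$ up to finitely many choices. The orbit $\Gamma gA$ is bounded exactly when the flat has bounded image in $\Gamma\backslash(\HH\times\HH)$. It is compact exactly when the stabilizer of the flat in $\Gamma$ acts cocompactly on it.

\subsection{Specialization}

Let $\eta$ be as in \eqref{eq:cond}. The condition says that $1+\eta^2$ is a norm from $K(\sqrt{-3})$. It is preserved by $\eta\mapsto\eta^{-1}$ and, in view of \eqref{eq:cube}, by $\eta\mapsto\eta^3$. The group $(\O_K/2\O_K)^\times$ has order at most $3$. Replacing $\eta$ by $\eta^{\pm3^k}$, and writing $\eta_j=\sigma_j(\eta)$, we may therefore assume that
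\begin{equation}\label{eq:eta}
\eta^2\equiv1\pmod{2\O_K},\qquad |\eta_1|=e^{L},\qquad |\eta_2|=e^{-L},
\end{equation}
where $L$ is as large as we wish.

Putting $t=\eta$ in the definition of $B$ gives a quaternion algebra $B_\eta$ over $K$. It is split by \eqref{eq:cond}. Fix an isomorphism $B_\eta\cong\Mat_2(K)$, and let
\[
\rho:\Delta\to\GL_2(K)
\]
be evaluation at $t=\eta$. Through $\rho_j=\sigma_j\circ\rho$, the group $\Delta$ acts on $\HH\times\HH$.

\begin{lemma}\label{lem:integral}
A subgroup of finite index in $\Delta$ is mapped by $\rho$ into $K^\times\Gamma$.
\end{lemma}

\begin{proof}
Let $K'=K(\sqrt2)$ and $R=\O_{K'}\otimes_\Z\O_E$. By \eqref{eq:eta}, the numbers $(1+\eta^2)/2$ and $(1\pm\eta)/\sqrt2$ are algebraic integers. Hence
\[
\mathcal R=R+R\,J/\sqrt2
\]
is an order in $B_\eta\otimes_KK'$, stable under $*$.

By \eqref{eq:norm}, $\rho[x,y,z]$ is a unit of $\mathcal R$ if $y\neq\pm x$, and $\rho[x,y,z]/\sqrt2$ is a unit of $\mathcal R$ if $y=\pm x$. Consequently
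\[
\rho(g)\in2^{a/2}\mathcal R^\times\quad\text{whenever $g\in\Delta$ and $\Nm(g)=\pm2^at^b$,}
\]
since this holds for the generators. So $\rho$ maps $\Delta^1=\{g\in\Delta:\Nm(g)=1\}$ into the norm one group of the order $\mathcal R\cap B_\eta$. Any two orders of $\Mat_2(K)$ have commensurable norm one groups, so this group is commensurable with $\Gamma$. Finally, $Z\Delta^1$ has index at most $[Z:Z^2]=8$ in $\Delta$.
\end{proof}

Identify $B_\eta\otimes_{\sigma_j}\R$ with $\End_\R(\C)$ by letting $J$ act as $\xi\mapsto(1+\eta_j^2)^{1/2}\bar\xi$. By the Skolem--Noether theorem, this representation is isomorphic to the standard one on $\R^2$. The Euclidean structure of $\C$ therefore defines a point $p_j\in\HH$. The point $p=(p_1,p_2)$ is fixed by $\rho(Z\mu)$.

For $g=\alpha+\beta J\in\Delta$, the displacement of $p_j$ is the logarithm of the ratio of the two singular values:
\[
d(p_j,\rho_j(g)p_j)=\log\frac{\bigl(|\alpha(\eta_j)|+(1+\eta_j^2)^{1/2}|\beta(\eta_j)|\bigr)^2}{|\Nm(g)(\eta_j)|}.
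\]
Comparing with \eqref{eq:dist}, we find that for fixed $g$ and $L\to\infty$,
\begin{equation}\label{eq:compare}
d(p_1,\rho_1(g)p_1)=d_\infty(g)L+O_g(1),\qquad d(p_2,\rho_2(g)p_2)=d_0(g)L+O_g(1).
\end{equation}

\subsection{From tiled flats to real flats}

We need a standard fact about broken geodesics. Write
\[
(x|y)_z=\tfrac12\bigl(d(x,z)+d(y,z)-d(x,y)\bigr).
\]

\begin{lemma}\label{lem:broken}
For every $c>0$ there is $C>0$ with the following property. Let $(x_n)_{n\in\Z}$ be points of $\HH$ with $(x_{n-1}|x_{n+1})_{x_n}\leq c$ and $d(x_n,x_{n+1})\geq C$ for all $n$. Then all $x_n$ lie within distance $C$ of one geodesic, and they converge to its two ends as $n\to\pm\infty$.
\end{lemma}

\begin{proof}
There is an absolute constant $\kappa$ such that
\[
(x|y)_z\geq\min\{(x|y')_z,(y'|y)_z\}-\kappa\qquad\text{and}\qquad d(z,[x,y])\leq(x|y)_z+\kappa
\]
for all points of $\HH$. Take $C=2c+5\kappa$.

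We claim that $(x_m|x_{k+1})_{x_k}\leq c+\kappa$ for $m<k$. This holds for $k=m+1$. If it holds for $k-1$, then
\[
(x_m|x_{k-1})_{x_k}=d(x_{k-1},x_k)-(x_m|x_k)_{x_{k-1}}\geq C-c-\kappa .
\]
Applying the first inequality to $x_{k-1},x_m,x_{k+1}$, with base point $x_k$, gives the claim for $k$.

By symmetry, $(x_n|x_{k+1})_{x_k}\geq C-c-\kappa$ for $n>k$. One more application of the first inequality gives
\[
(x_m|x_n)_{x_k}\leq c+2\kappa\qquad(m<k<n).
\]
It follows that $d(x_0,x_n)\geq\kappa|n|$, and that $(x_k|x_n)_{x_0}\to\infty$ as $k,n\to+\infty$ or $k,n\to-\infty$. So the sequence has a limit on the boundary in each direction. Also $x_k$ is within $c+3\kappa$ of $[x_{-n},x_n]$ for $n>|k|$. Letting $n\to\infty$ completes the proof.
\end{proof}

Let $F$ be a tiled flat. Identify it with $\R^2$ so that its even vertices form the lattice
\[
\Lambda=\{q\in\Z^2:q_1+q_2\text{ is even}\}.
\]
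For $q\in\Lambda$ choose $\delta_q\in\Delta$ with $\delta_qo=q$. By Lemma~\ref{lem:stab}, the point $\rho(\delta_q)p$ does not depend on this choice. In the next proposition the implied constants, and the required size of $L$, are absolute. In particular they do not depend on $F$.

\begin{proposition}\label{prop:shadow}
If $L$ is large enough, there are a flat $\widehat F=\ell_1\times\ell_2\subset\HH\times\HH$, identified with $\R^2$ by arc length, and a map $f:\Lambda\to\widehat F$ such that
\begin{enumerate}
\item $f(q)$ is the point of $\widehat F$ nearest to $\rho(\delta_q)p$, and their distance is $O(1)$;
\item the map $q\mapsto f(q)-Lq$ has Lipschitz constant $O(1)$;
\item every point of $\widehat F$ is within distance $2L$ of $f(\Lambda)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $x_q=\rho_1(\delta_q)p_1$. Suppose that $q,q'\in\Lambda$ are joined by at most four diagonal steps. By \eqref{eq:tile}, $\delta_q^{-1}\delta_{q'}$ lies modulo $Z$ in a fixed finite set. So \eqref{eq:compare} gives
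\begin{equation}\label{eq:local}
d(x_q,x_{q'})=|q_1-q_1'|\,L+O(1).
\end{equation}
Hence Lemma~\ref{lem:broken} applies to every row $n\mapsto x_{q+(2n,0)}$, with $c=O(1)$. Corresponding terms of adjacent rows are at distance $L+O(1)$, so adjacent rows have the same two limits. Thus there is a single geodesic $\ell_1$ within distance $O(1)$ of all the $x_q$. We orient it towards the limit as $q_1\to+\infty$.

Let $f_1(q)\in\R$ be the coordinate of the projection of $x_q$ to $\ell_1$. Then \eqref{eq:local} holds with $|f_1(q)-f_1(q')|$ on the left. Along a row, one step changes $f_1$ by $2L+O(1)$ in absolute value, and two steps change it by $4L+O(1)$. So all the steps have the same sign, and our orientation makes it positive.

The number $f_1(q+(1,\pm1))$ is at distance $L+O(1)$ from both $f_1(q)$ and $f_1(q+(2,0))$. Therefore
\[
f_1(q+(1,\pm1))=f_1(q)+L+O(1).
\]
The same argument, with columns and $\rho_2$, gives $\ell_2$ and $f_2$. Then $f=(f_1,f_2)$ satisfies (1) and (2).

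Extend $f(q)-Lq$ to a map $h:\R^2\to\R^2$ with Lipschitz constant $O(1)$. Once $L$ exceeds this constant, the contraction principle shows that $\xi\mapsto L\xi+h(\xi)$ is onto. This map is $2L$-Lipschitz, and every point of $\R^2$ is within distance $1$ of $\Lambda$. This proves (3).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Fix $\eta$ with $L$ sufficiently large. By Lemma~\ref{lem:integral}, $\rho(\Delta)p$ is contained in finitely many $\Gamma$-orbits. By Proposition~\ref{prop:shadow}, all the flats $\widehat F$ therefore project into one compact set $D\subset\Gamma\backslash(\HH\times\HH)$. Let $\Omega$ be the set of points $\Gamma g$ whose flat $gA\cdot(i,i)$ projects into $D$. It is compact and $A$-invariant.

Consider the tiled flats $F_w$ of \S\ref{sec:flats}. The elements $\rho(\phi_w(g_\pm))$ permute the points $\rho(\delta_q)p$ by translating $q$ by $3^n(\pm1,1)$. Hence they fix the ends of $\ell_1$ and $\ell_2$, and they act on $\widehat F_w$ by translations. By Proposition~\ref{prop:shadow}(2), the translation vectors are
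\[
3^n\bigl((\pm L,L)+O(1)\bigr),
\]
which are linearly independent. By Lemma~\ref{lem:integral}, suitable powers of these two isometries belong to the image of $\Gamma$. So $\widehat F_w$ corresponds to compact $A$-orbits in $\Omega$.

We can now identify $\widehat F_w$. By \eqref{eq:periods}, the ends of $\ell_j$ are the two eigenlines of the map $\xi\mapsto\Pi_w(\eta_j)\bar\xi$ of $\C$. These are $\R e^{i\theta/2}$ and $\R ie^{i\theta/2}$, where $\theta=\arg\Pi_w(\eta_j)$. They are orthogonal, so $\ell_j$ passes through $p_j$. Moreover $\ell_j$ determines $\theta$ modulo $\pi$. For $j=2$ this angle is
\[
\theta_w=\sum_{k<n}\epsilon_k\vartheta_k,\qquad\text{where}\quad \omega_k=e^{2\pi i\epsilon_k/3},\quad\epsilon_k=\pm1,\quad \vartheta_k=\arg\bigl(1+e^{2\pi i/3}\eta_2^{\,2\cdot3^k}\bigr).
\]
We have $\vartheta_k\asymp e^{-2\cdot3^kL}$. Since $L$ is large,
\begin{equation}\label{eq:angles}
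\sum_{k\geq0}\vartheta_k<\frac\pi4,\qquad \vartheta_k>\sum_{l>k}\vartheta_l>0\quad\text{for all }k .
\end{equation}

Taking all $\epsilon_k=1$ and letting $n$ vary, we obtain infinitely many distinct flats $\widehat F_w$ through $p$. The $\Gamma$-translates of a flat with cocompact stabilizer form a locally finite family, so only finitely many of them pass through $p$. Hence our flats give infinitely many compact orbits in $\Omega$. This proves (1).

Next let $w$ be an infinite word. The flats through $p$ form a compact set, so the flats attached to the finite prefixes of $w$ have a convergent subsequence. Its limit passes through $p$ and projects into $D$. Its second geodesic has angle $\sum_{k\geq0}\epsilon_k\vartheta_k$. By \eqref{eq:angles}, different infinite words give different angles modulo $\pi$.

We thus have continuum many flats and, since $\Gamma$ is countable, continuum many $A$-orbits in $\Omega$. Only countably many orbits are compact, because the flat of a compact orbit is the product of the two axes of an element of $\Gamma$. This proves (2), and (3) follows by \S\ref{sec:isolation}. \qed

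\subsection{Proof of Corollary~\ref{cor:main}}

Let $gA\cdot(i,i)$ be one of the flats just constructed, and write $g_j=\left(\begin{smallmatrix}a_j&b_j\\c_j&d_j\end{smallmatrix}\right)$. Applying \eqref{eq:product} to the vector $(0,1)g$ shows that $d_j\neq0$. So $g=u(\bx)b$, where $x_j=b_j/d_j$ and $b$ is a pair of lower triangular matrices. For $a=g(\br)_s$ we have
\[
\Gamma u(\bx)a=\Gamma ga\cdot(a^{-1}b^{-1}a).
\]
The first factor lies in $\Omega$. The second is bounded uniformly in $\br$ and $s\geq0$, because the conjugation multiplies the lower left entries by $e^{-2r_js}\leq1$.

Finally, $x_2$ is an end of $\ell_2$, and distinct geodesics through $p_2$ have no end in common. So we obtain continuum many vectors $\bx$. \qed

\section{Fields satisfying the condition}

\subsection{Proof of Theorem~\ref{thm:fields}}

For the first three fields, put $\tau=(1+\sqrt5)/2$ and use
\[
1+(3+2\sqrt2)^2=3(2+\sqrt2)^2,\qquad 1+(2+\sqrt3)^2=1+3\Bigl(\frac{2+\sqrt3}{\sqrt3}\Bigr)^2,\qquad 1+(\tau^2)^2=3\tau^2 .
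\]

Now let $T=12m$ with $m$ as in the theorem. Put $\eta=\frac12(T+\sqrt{T^2-4})$, a unit of $K=\Q(\sqrt{36m^2-1})$. We have $1+\eta^2=T\eta$ and $(1+\eta)^2=(T+2)\eta$. So $B_\eta$ is obtained by extension of scalars from the rational quaternion algebra $(-3,T(T+2))$, which is split over $\R$. By the Hasse principle for quaternion algebras, $B_\eta$ is split provided that no prime $\ell$ at which this rational algebra ramifies is split in $K$.

The number $36m^2-1$ is $3$ modulo $4$ and $2$ modulo $3$, so neither $2$ nor $3$ splits in $K$. If the algebra ramifies at $\ell\geq5$, then $\ell\equiv2\pmod3$ and $\ell$ divides $T(T+2)$ to an odd power. There are two cases.
\begin{itemize}
\item If $\ell\mid T+2$, then $\ell$ divides $T^2-4$ to an odd power, so it ramifies in $K$.
\item If $\ell\mid T$, then $\ell\equiv11\pmod{12}$ by the choice of $m$. So $T^2-4\equiv-4$ is a non-residue modulo $\ell$, and $\ell$ is inert in $K$.
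\end{itemize}
Hence $B_\eta$ is split, which is \eqref{eq:cond}.

The excluded primes have density $1/4$. By Landau's theorem on integers whose prime factors lie in given residue classes \cite{La}, the number of admissible $T\leq Y$ is $\asymp Y(\log Y)^{-1/4}$. For all but $O(\sqrt Y)$ of these $T$, the unit $\eta$ is not a proper power of a totally positive unit. It is then the smallest totally positive unit of $K$ exceeding $1$, so these values of $T$ give distinct fields. \qed

\subsection{A local obstruction}\label{sec:obstruction}

Suppose that $2$ splits in $K$. Then $1+\eta^2$ has valuation one in $\Q_2$ for every unit $\eta$, whereas nonzero values of $a^2+3b^2$ have even valuation. Suppose instead that $3$ splits. Then $1+\eta^2\equiv2\pmod3$ in $\Z_3$, whereas units of the form $a^2+3b^2$ are congruent to $1$. So \eqref{eq:cond} fails in both cases, for instance for $\Q(\sqrt7)$ and $\Q(\sqrt{17})$. We do not know whether every bounded $A$-orbit is compact for these fields.

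\end{document}
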